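\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Om}{\Omega}
\newcommand{\mA}{\mathcal A}
\newcommand{\mM}{\mathcal M}
\newcommand{\mT}{\mathcal T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ds}{D^\sharp}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Quasiconvexity and existence of minimisers\\ for a planar elasticity model in computer vision}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns the nonlinear elasticity model of Ball and Horner, in which two images are matched by minimising an integral functional over Sobolev homeomorphisms. For planar images we extend their existence theorem from polyconvex to quasiconvex stored energies. The energy blows up as the Jacobian tends to zero, and a doubling condition replaces the upper growth bound of the classical quasiconvex theory. Under matching upper and lower bounds we also identify the relaxed functional, and deduce that quasiconvexity is necessary as well as sufficient for lower semicontinuity. The same method gives minimisers for the pure displacement problem of planar elasticity with a doubling $W^{1,2}$-quasiconvex stored energy.

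The main tool is a cut-off theorem that preserves orientation and injectivity, at a cost linear in the energy. It is proved by lifting the deformation through a branched covering of the sphere by a disc.
\end{abstract}

\section{Introduction}
In the model of Ball and Horner \cite{BH}, an image is a bounded Lipschitz domain $\Om_i\subset\R^n$ with a bounded measurable intensity map $c_i$. Two images are compared by minimising
\begin{equation}\label{I}
I(y)=\int_{\Om_1}\psi(c_1(x),c_2(y(x)),Dy(x))\,dx
\end{equation}
over orientation-preserving homeomorphisms of $\Om_1$ onto $\Om_2$, which may slide along the boundary. The main theorem of \cite{BH} gives a minimiser when $\psi$ is continuous, coercive and \emph{polyconvex} in the gradient. Our aim is to replace polyconvexity by quasiconvexity when $n=2$.

The obstacle, recalled in the last section of \cite{BH}, is an old one. The theory of Morrey \cite{Morrey} and Acerbi \& Fusco \cite{AF} modifies a sequence near the boundary of a small ball so that it takes affine values there. This is done by convex interpolation, which destroys the condition $\det Dy>0$. Existence for quasiconvex energies that blow up as $\det Dy\to0$ is the first problem in Ball's list \cite{Ball02}.

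The closest results known to us are the following. Bene\v{s}ov\'a \& Kru\v{z}\'ik \cite{BK} found an injective cut-off for uniformly bi-Lipschitz planar sequences, and Bene\v{s}ov\'a \& Kampschulte \cite{BKa} one for uniformly quasiconformal sequences. A bound on an integral energy gives neither property. Astala, Faraco, Guerra, Koski \& Kristensen \cite{A1,A2} obtained existence for a class of non-polyconvex planar energies by means of a stronger condition, principal quasiconvexity. Conti \& Dolzmann \cite{CD} determined the relaxation under the determinant constraint, in all dimensions, provided that the quasiconvex envelope is polyconvex.

Section \ref{model} introduces the doubling condition and quasiconvexity. The existence theorem (Theorem \ref{main}) is proved in Section \ref{exist}. For $n=2$ it contains that of \cite{BH}, and it rests on a new cut-off (Theorem \ref{cut}). A variant (Theorem \ref{elast}) answers Ball's question for the planar pure displacement problem with a doubling energy, quasiconvexity being understood in the sense of Ball \& Murat \cite{BM}. In Section \ref{relax} we compute the relaxation of \eqref{I} (Theorem \ref{rel}), prove that quasiconvexity is necessary, and give an example. Section \ref{remarks} lists what remains open.

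\section{The planar model and quasiconvexity}\label{model}
Let $\Om_1,\Om_2\subset\R^2$ be homeomorphic bounded Lipschitz domains, and let $K$ be a compact convex set of intensities in some Euclidean space. We write $M_+$ for the $2\times2$ matrices with positive determinant, $|A|$ for the Euclidean norm, and $v_1(A)\le v_2(A)$ for the singular values. We put $B_r=B(0,r)$ and $B=B_1$, and identify $\R^2$ with $\mathbb C$. The admissible set is
\[
\mA=\{y\in W^{1,2}(\Om_1,\R^2): y\text{ is a homeomorphism onto }\Om_2,\ \det Dy>0\text{ a.e.},\ y^{-1}\in W^{1,2}\}.
\]

A \emph{gauge} is a continuous function $\omega:M_+\to(0,\infty)$ satisfying $1+|A|^2\le C\omega(A)$ and the doubling condition
\begin{equation}\label{doub}
\omega(A')\le C\omega(A)\quad\text{whenever }\tfrac12\le v_i(A')/v_i(A)\le2,\ i=1,2.
\end{equation}
By iteration,
\begin{equation}\label{PAQ}
\omega(PAP')\le C_\kappa\,\omega(A)\quad\text{if }\det(PP')>0\text{ and }\kappa^{-1}\le v_i(P),v_i(P')\le\kappa .
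\end{equation}
For example, $1+|A|^p+|A^{-1}|^q\det A+(\det A)^{-s}$ is a gauge for all $p\ge2$ and $q,s\ge0$. So is any continuous function lying between two positive multiples of a gauge; isotropy is not required. Condition \eqref{doub} also holds for $1+W$ whenever $W\ge0$ is $C^1$ and satisfies the stress bounds
\[
|DW(A)A^T|+|A^TDW(A)|\le C(1+W(A))
\]
considered in \cite{Ball02}. Indeed, these bound the $t$-derivatives of $\log(1+W(e^{tH}A))$ and $\log(1+W(Ae^{tH}))$ by $C|H|$, and \eqref{doub} follows from the singular value decomposition.

Given a gauge $\omega$, let $\mT$ be the set of homeomorphisms $\varphi$ of $\bar B$ with $\varphi\in W^{1,2}$, $\det D\varphi>0$ a.e., $\varphi=\id$ on $\partial B$ and $\omega(D\varphi)\in L^1(B)$. For continuous $W$ with $0\le W\le C\omega$ set
\[
QW(A)=\inf_{\varphi\in\mT}\fint_BW(AD\varphi)\,dx .
\]
We call $W$ \emph{$\omega$-quasiconvex} if $QW=W$. This is implied by \emph{$W^{1,2}$-quasiconvexity} \cite{BM}, which requires $W(A)\le\fint_BW(AD\varphi)\,dx$ for all $A\in M_+$ and all $\varphi\in\id+W^{1,2}_0(B,\R^2)$ with $\det D\varphi>0$ a.e. That in turn is implied by \emph{polyconvexity}, meaning that $W(A)$ is a convex function of $(A,\det A)$. By \eqref{PAQ} and dominated convergence, $QW$ is an infimum of continuous functions. It is therefore upper semicontinuous, also jointly in any parameters on which $W$ depends continuously.

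We use three known facts about maps $u\in W^{1,2}(U,\R^2)$, with $U\subset\R^2$ open, such that $\det Du>0$ a.e.
\begin{itemize}
\item[(F1)] (See \cite{FG,HK}.) The map $u$ has a continuous representative. It is differentiable a.e.\ and satisfies $\int_E\det Du\,dx=\int\#(E\cap u^{-1}(z))\,dz$ for measurable $E$. In particular, images and preimages of null sets are null. If $B(x,R)\subset U$ and $r<R$, then $(\operatorname{osc}_{B(x,r)}u)^2\le C\|Du\|_2^2/\log(R/r)$.
\item[(F2)] (M\"uller \cite{Mu}.) If such maps $u_j$ converge weakly to $u$ in $W^{1,2}$, then $\det Du_j\rightharpoonup\det Du$ in $L^1(E)$ for every compact $E\subset U$.
\item[(F3)] (See \cite{HK}.) If $u$ is a homeomorphism and $|Du|^2/\det Du\in L^1$, then $u^{-1}\in W^{1,2}_{\rm loc}$ and $\int_{u(U)}|D(u^{-1})|^2dz=\int_U|Du|^2/\det Du\,dx$.
\end{itemize}
By (F1), the chain rule holds a.e.\ when $u$ is composed on either side with a bi-Lipschitz map.

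\section{Existence of minimisers}\label{exist}
\subsection{Hypotheses}
Our assumptions are as follows. The starred ones replace (H2) and (H3) of \cite{BH}.
\begin{itemize}
\item[(H1)] (\emph{Continuity}) $\psi:K\times K\times M_+\to[0,\infty)$ is continuous.
\item[(H2)$^*$] (\emph{Coercivity}) $|A|^2+|A|^2/\det A\le C(1+\psi(c,d,A))$, and $\psi(c,d,A)\to\infty$ uniformly as $\det A\to0$.
\item[(H3)$^*$] (\emph{Quasiconvexity}) $\psi=\psi_1+\psi_2$ with $\psi_1,\psi_2\ge0$ continuous. Each $\psi_2(c,d,\cdot)$ is polyconvex. For some gauge $\omega$,
\[
\psi_1(c,d,A)\le C\omega(A),\qquad\omega(A)\le C(1+\psi(c,d,A)),
\]
and each $\psi_1(c,d,\cdot)$ is $\omega$-quasiconvex.
\item[(H4)] (\emph{Measurable intensities}) $c_i\in L^\infty(\Om_i,K)$ for $i=1,2$.
\item[(H5)] (\emph{Coupling}) The quotient $|\psi_1(c,d,A)-\psi_1(c',d',A)|/(1+\psi(c,d,A))$ satisfies one of the following:
\begin{itemize}
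\item[(a)] it tends to $0$, uniformly in $c,d,c',d'$, as $A$ leaves every compact subset of $M_+$;
\item[(b)] it tends to $0$ uniformly as $|c-c'|+|d-d'|\to0$, and $c_1,c_2$ are continuous a.e.
\end{itemize}
\end{itemize}
The basic case is the class of integrands proposed in \cite{BH},
\begin{equation}\label{basic}
\psi(c,d,A)=\Psi(A)+f(c,d,\det A),
\end{equation}
with $f\ge0$ continuous and convex in its last variable. Here (H3)$^*$ and (H5) hold as soon as $\Psi\ge0$, the function $\omega=1+\Psi$ is a gauge, and $\Psi$ is $\omega$-quasiconvex.

\subsection{Existence theorem}
\begin{theorem}\label{main}
Assume {\rm(H1), (H2)$^*$, (H3)$^*$, (H4)} and {\rm(H5)}. Every sequence $y_j\in\mA$ with $\sup_jI(y_j)<\infty$ has a subsequence which converges uniformly, and weakly in $W^{1,2}$, to some $y\in\mA$ with
\[
I(y)\le\liminf_{j\to\infty}I(y_j).
\]
Consequently $I$ attains its minimum on $\mA$, and on every nonempty subset of $\mA$ that is relatively closed under uniform convergence.
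\end{theorem}
The last clause covers landmark constraints and prescribed boundary values.

We first compare the hypotheses with earlier ones. Since $|A^{-1}|^2\det A=|A|^2/\det A$, the choice $\psi_1=0$, $\omega=1+|A|^2$ recovers the planar theorem of \cite{BH}, without the superlinear growth in $\det A$ assumed there. Existence in \cite{BK} requires a penalty on the $L^\infty$ norms of $Dy$ and $Dy^{-1}$. Quasiconvex energies comparable to $1+|A|^p+|A^{-1}|^p\det A+(\det A)^{-1}$ are singled out in that paper as beyond the known methods; Theorem \ref{main} covers them for every $p\ge2$. In \cite{A2} the principally quasiconvex term, which may change sign, is bounded by a multiple of $1+\max\{|A|^p,-\log\det A,|A|^2/\det A\}$ with $p<2$. Coercivity comes from an added polyconvex term of higher order, so that the first term is equi-integrable. Here the quasiconvex term may be the whole energy, and it may concentrate.

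\subsection{A cut-off theorem}
Let $\Sp=\mathbb C\cup\{\infty\}$, with chordal distance and area
\[
\chi(z,w)=\frac{|z-w|}{\sqrt{(1+|z|^2)(1+|w|^2)}},\qquad d\sigma=\frac{dz}{(1+|z|^2)^2}.
\]
Let $\mM$ be the class of continuous maps $u:\Sp\to\Sp$ that are $W^{1,2}$ with a.e.\ positive Jacobian in local charts, and for which the points with exactly one preimage are dense. Fix a gauge $\omega$, and for $u\in\mM$ put
\[
\Ds u(z)=\frac{1+|z|^2}{1+|u(z)|^2}Du(z),\qquad\mu_u=\omega(\Ds u)\,\sigma .
\]
Thus $\Ds u$ is the derivative in the spherical metric. We call a sequence $u_j\in\mM$ \emph{$\Lambda$-flat} if $u_j\to\id$ uniformly on $\Sp$ and
\begin{equation}\label{flat}
\limsup_{j\to\infty}\int f\,d\mu_{u_j}\le\Lambda\int f\,d\sigma\quad\text{for all continuous }f:\Sp\to[0,\infty).
\end{equation}

\begin{theorem}\label{cut}
Let $(u_j)$ be $\Lambda$-flat. Let $N\ge8$ be an integer, and put $s_N=1-1/N$, $R_N=1+6\pi/N$. For all large $j$ there is a continuous map $v_j:\bar B_{R_N}\to\bar B_{R_N}$ of class $W^{1,2}$, with $\det Dv_j>0$ a.e., such that $v_j=u_j$ in $B_{s_N}$, $v_j=\id$ on $\partial B_{R_N}$, and
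\begin{equation}\label{cost}
\limsup_{j\to\infty}\int_{B_{R_N}\setminus B_{s_N}}\omega(Dv_j)\,dx\le\frac{C\Lambda}N .
\end{equation}
The constant $C$ depends only on $\omega$. If $u_j$ is a homeomorphism, then so is $v_j$.
\end{theorem}

We shall solve $\beta\circ v_j=u_j\circ\beta$, where $\beta:B_{R_N}\to\Sp$ is a branched covering that equals the identity on $B$ and whose sheets shrink towards $\partial B_{R_N}$. The idea that such a lift is the identity on the ideal boundary comes from Kirby's torus trick \cite{Kirby} and its hyperbolic form due to Sullivan \cite{Sul}. Sending the triangles of a triangulation alternately to two hemispheres goes back to Alexander \cite{Alex}. What matters here is that the lift involves $u_j$ only once, and never its inverse, so that the energy estimate is linear.

Put $\theta=2\pi/N$, $a_k=e^{ik\theta}$ for $k\in\mathbb Z/N\mathbb Z$, $Z=\{a_k\}$ and $X=B_{R_N}$. By the \emph{hemispheres} we mean $\bar B$ and $\Sp\setminus B$. Let $U_k$ be the complement in $\Sp$ of the closed arc of $\partial B$ that joins $a_{k+1}$ to $a_{k-1}$ and avoids $a_k$. In this subsection $\approx$ denotes two-sided bounds with absolute constants.

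\begin{lemma}\label{cover}
There are a continuous map $\beta:X\to\Sp$ and a locally finite decomposition of $X$ into closed cells with the following properties.
\begin{itemize}
\item[\rm(i)] One cell is $\bar B$. It has level $0$, and $\beta=\id$ on it. The others are curvilinear triangles, arranged in $N$ columns and in levels $m\ge0$. Column $k$ lies within distance $C/N$ of $a_k$, and contains $6\cdot3^m$ triangles of level $m$, each of diameter at most $C3^{-m}/N$. The levels of cells that meet differ by at most $1$.
\item[\rm(ii)] Each cell is mapped onto a hemisphere by an orientation-preserving homeomorphism, which is bi-Lipschitz into $(\Sp,\chi)$. At a.e.\ point $x$ of a cell of level $m$,
\begin{equation}\label{Dbeta}
v_i(D\beta(x))\approx\lambda(x):=3^m(1+N^2|\beta(x)-x|^2),\qquad i=1,2 .
\end{equation}
\item[\rm(iii)] The set $V=\beta^{-1}(Z)$ is closed and discrete in $X$, and $\beta:X\setminus V\to\Sp\setminus Z$ is a locally bi-Lipschitz covering map. The set $\beta^{-1}(U_k)$ is a disjoint union of open neighbourhoods $\mathrm{St}(p)$ of the points $p\in\beta^{-1}(a_k)$, and $\mathrm{St}(p)$ lies in the union of the cells containing $p$.
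\end{itemize}
\end{lemma}

\begin{proof}
\emph{The cells.} The squares $3^{-m}([2l,2l+2]\times[1,3])$, with $m\ge0$ and $l\in\mathbb Z$, tile $\R\times(0,3]$. In each square, give the label $0$ to the four corners and to the two points trisecting the lower side. Give the label $1$ to the midpoints of the six resulting boundary segments, and the label $2$ to the centre. Join the centre to the twelve labelled boundary points. This triangulates $\R\times(0,3]$, and every triangle has one vertex of each label. Its level is the index $m$ of its square.

The line $s=0$ runs along sides of squares. Since $3^m$ is odd, the line $s=1$ bisects a square of every level. Hence the \emph{column} $[0,1]\times(0,3]$ is a union of triangles, $6\cdot3^m$ of them of level $m$. On both of its vertical sides the vertices are at heights $3\cdot3^{-m}$ and $2\cdot3^{-m}$. Their labels are $0$ and $1$ respectively on the left side, and $1$ and $2$ on the right side. The top of the column is a single edge, running from label $0$ to label $1$.

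Translate this labelled column to each $[k,k+1]\times(0,3]$, and transfer the result to $X\setminus B$ by
\[
(s,t)\mapsto(1+\theta(3-t))e^{i\theta s}.
\]
The derivative of this map has singular values $\approx\theta$. We obtain cells as in (i).

\emph{The map.} Let $T$ be a fixed triangle with vertices labelled $0,1,2$. Choose a homeomorphism $q$ of $T$ onto $\{\operatorname{Im}w\ge0\}\cup\{\infty\}$, bi-Lipschitz for $\chi$, which sends the vertex $l$ to the number $l$ and maps the sides $01$ and $12$ affinely onto $[0,1]$ and $[1,2]$. This is possible because both sets are bi-Lipschitz copies of $\bar B$, and a bi-Lipschitz self-map of $\partial B$ extends radially.

Let $\tau(s)=(2/\theta)\tan(\theta s/2)$ on $[0,2]$, extended continuously to $\R$ with slope $1$, and put $\tau(s+it)=\tau(s)+it$. Since $N\ge8$ we have $1\le\tau'\le2$ on $\R$, so $\tau$ is bi-Lipschitz on $\Sp$ with an absolute constant. Set
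\[
M(w)=\frac{2+i\theta w}{2-i\theta w},\qquad q_N=M\circ\tau\circ q:T\to\bar B .
\]
Then $M(\tau(s))=e^{i\theta s}$ for $0\le s\le2$.

For a triangle in column $k$, let $L$ be the label-preserving map onto $T$ that is affine in the coordinates $(s,t)$. Define $\beta$ on this triangle to be whichever of
\[
a_k\,(q_N\circ L),\qquad a_k\big/\,\overline{q_N\circ L}
\]
preserves orientation. The two expressions agree on the edges, so $\beta$ is continuous on each column. An edge of type $12$ in column $k$ and an edge of type $01$ in column $k+1$ are both mapped at constant speed onto the arc from $a_{k+1}$ to $a_{k+2}$. Hence $\beta$ is continuous across the sides of the columns. It is the identity on their tops, and we put $\beta=\id$ on $B$.

If $z=M(w)$, a direct computation gives
\[
(1+|w|^2)|M'(w)|=\frac\theta4|z+1|^2+\frac1\theta|z-1|^2\approx\theta(1+N^2|z-1|^2).
\]
Moreover $1/\overline{M(w)}=M(\bar w)$, and the derivative of $L$ with respect to $x$ has singular values $\approx3^m/\theta$. For either choice of $\beta$ we therefore have $v_i(D\beta)\approx3^m(1+N^2|\beta-a_k|^2)$. This is \eqref{Dbeta}, since $|x-a_k|\le C/N$.

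\emph{The covering property.} Let $e_k$ be the open arc from $a_k$ to $a_{k+1}$. Each cell contains exactly one point above $a_k$ and exactly one boundary arc above $e_k$. All vertices lie in $V$, so this arc belongs to exactly two cells. They induce opposite orientations on it, and so are mapped onto opposite hemispheres. Thus the open sets $(\Sp\setminus\partial B)\cup e_k$, whose union is $\Sp\setminus Z$, are evenly covered. Both $\beta$ and its local inverses are locally Lipschitz, being continuous and Lipschitz on either side of such an arc.

Finally, let $\mathrm{St}(p)$ consist of $p$, the arcs above $e_{k-1}$ and $e_k$ that end at $p$, and the interiors of the cells containing $p$. These sets are open and partition $\beta^{-1}(U_k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cut}]
Put $\rho=1/(10N)$. Throughout, $N$ is fixed and $j$ is large.

\emph{Step 1: fixing the branch values.} Choose points $b_{k,j}\to a_k$ that have a single preimage $b'_{k,j}$ under $u_j$. Then $b'_{k,j}\to a_k$ too. Take $\zeta\in C_0^\infty(B_\rho)$ with $\zeta(0)=1$, let
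\[
\alpha_j(z)=z+\sum_k\zeta(z-a_k)(b_{k,j}-a_k),
\]
and define $\alpha_j'$ in the same way from the $b'_{k,j}$. These are diffeomorphisms tending to the identity in $C^1$. By \eqref{PAQ} the maps $\alpha_j^{-1}\circ u_j\circ\alpha'_j$ form a $C\Lambda$-flat sequence, and they agree with $u_j$ on $B_{s_N}$. We may therefore assume that
\[
u_j^{-1}(a_k)=\{a_k\}\quad\text{for all }k .
\]
We now write $u=u_j$, and assume also that $|u(z)-z|<\rho/10$ for $|z|\le2$.

\emph{Step 2: the lift.} For $z\notin Z$ we choose a path $\gamma_z$ from $z$ to $u(z)$ in $\Sp\setminus Z$. If $z$ lies outside all the discs $\bar B(a_k,\rho)$, take the shortest spherical geodesic.

On $0<|z-a_k|<2\rho$ the function $(u(z)-a_k)/(z-a_k)$ is continuous and nonzero. It is within $1/10$ of $1$ where $|z-a_k|\ge\rho$. It thus has winding number zero, and so has a continuous logarithm $\ell$ that agrees with the principal branch where $|z-a_k|\ge\rho$. On this punctured disc take
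\[
\gamma_z(t)=a_k+(z-a_k)e^{t\ell(z)},\qquad0\le t\le1 .
\]
This path lies in $B(a_k,3\rho)\setminus\{a_k\}\subset U_k$.

Where both definitions apply, both paths lie in the disc $B(z,\rho)$, which misses $Z$, so they are homotopic in $\Sp\setminus Z$. The $U_k$ form an open cover of $\Sp$, so for large $j$ every $\gamma_z$ lies in some $U_k$. Any $\gamma_z$ that meets $\bar B$ has diameter at most $6\rho<1/N$.

For $x\in X\setminus V$, let $v(x)$ be the endpoint of the lift of $\gamma_{\beta(x)}$ that starts at $x$. Put $v=\id$ on $V\cup\partial X$. Then
\begin{equation}\label{lift}
\beta\circ v=u\circ\beta\quad\text{in }X,
\end{equation}
and $v$ is continuous on $X\setminus V$ by homotopy lifting. If $x\to p\in V$, then eventually $v(x)\in\mathrm{St}(p)$, and $\beta(v(x))\to\beta(p)$. Since $\beta$ is a homeomorphism on each of the finitely many cells containing $p$, it follows that $v(x)\to p$.

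Each lifted path lies in a single set $\mathrm{St}(p)$. Hence $x$ and $v(x)$ belong to cells whose levels differ by at most $1$, and $|v(x)-x|\to0$ as $x\to\partial X$. So $v$ is continuous on $\bar X$. The part of a lifted path in $\bar B$ is contained in $\gamma_{\beta(x)}$, and the remainder lies within $C/N$ of $p$. As the path is connected,
\begin{equation}\label{disp}
|v(x)-x|\le C/N\quad\text{for all }x\in X .
\end{equation}
If $x\in B_{s_N}$, then $\gamma_x$ lies in $B$ and is its own lift, so $v(x)=u(x)$.

Lifting $\gamma_z$ gives a bijection from $\beta^{-1}(z)$ to $\beta^{-1}(u(z))$. If $u$ is a homeomorphism, $v$ is therefore a continuous bijection of $\bar X$, and hence a homeomorphism.

\emph{Step 3: the energy.} By \eqref{lift} and Lemma \ref{cover}(iii), $v\in W^{1,2}_{\rm loc}(X\setminus V)$. With $z=\beta(x)$, we have a.e.
\[
Dv(x)=D\beta(v(x))^{-1}Du(z)D\beta(x),\qquad\det Dv(x)>0 .
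\]
The function $(z,x)\mapsto(1+N^2|z-x|^2)/(1+|z|^2)$ extends to a continuous positive function on $\Sp\times\bar X$. For large $j$ it therefore changes by a factor of at most $2$ when $z$ is replaced by $u(z)$. Together with \eqref{disp} and the bound on levels, this gives
\[
\frac{\lambda(x)}{\lambda(v(x))}\approx\frac{1+N^2|z-x|^2}{1+N^2|u(z)-x|^2}\approx\frac{1+|z|^2}{1+|u(z)|^2}.
\]
By \eqref{Dbeta}, $Dv(x)=P\,\Ds u(z)P'$ for matrices $P,P'$ with singular values $\approx1$. Hence, with $C$ independent of $N$,
\[
\omega(Dv(x))\le C\omega(\Ds u(\beta(x)))\quad\text{a.e.\ in }X .
\]
On a triangle $\Delta$ of level $m$ in column $k$, the substitution $z=\beta(x)$ now yields
\[
\int_\Delta\omega(Dv)\,dx\le C9^{-m}\int_{\R^2}\frac{\omega(\Ds u(z))}{(1+N^2|z-a_k|^2)^2}\,dz .
\]
There are $6\cdot3^m$ such triangles, so the sum over $m$ converges. Let $\Phi_N(z)=\sum_k(1+N^2|z-a_k|^2)^{-2}$. Since $\Phi_N\ge1/C$ on $B\setminus B_{s_N}$, we obtain
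\[
\int_{X\setminus B_{s_N}}\omega(Dv)\,dx\le C\int_\Sp(1+|z|^2)^2\Phi_N(z)\,d\mu_u .
\]
The last integrand is continuous on $\Sp$, and $\int_{\R^2}\Phi_N\,dz=\pi/N$. Thus \eqref{flat} gives \eqref{cost}. In particular $Dv\in L^2(X)$. Isolated points are removable for bounded $W^{1,2}$ functions, so $v\in W^{1,2}(X,\R^2)$.
\end{proof}

\begin{corollary}\label{jensen}
Let $(u_j)$ be $\Lambda$-flat, let $A\in M_+$, and let $W$ be continuous with $0\le W\le C\omega$. Then $\liminf_j\fint_BW(ADu_j)\,dx$ is at least $QW(A)$ if the $u_j$ are homeomorphisms, and at least $W(A)$ if $W$ is $W^{1,2}$-quasiconvex.
\end{corollary}
\begin{proof}
In either case $\varphi_j(x)=v_j(R_Nx)/R_N$ is an admissible test map. By \eqref{PAQ},
\[
\pi R_N^2\fint_BW(AD\varphi_j)\,dx\le\int_BW(ADu_j)\,dx+C_A\int_{B_{R_N}\setminus B_{s_N}}\omega(Dv_j)\,dx .
\]
Let $j\to\infty$ and then $N\to\infty$.
\end{proof}

\subsection{Extension to the sphere}
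Theorem \ref{cut} requires maps defined on all of $\Sp$. We obtain them by the classical device of repeated reflection. Let $\Om_1$, and hence $\Om_2$, have $g+1$ boundary curves. Let $D_l$ be the open unit disc centred at the real number $3l$, and put $G=\Sp\setminus\bigcup_{l=0}^g\bar D_l$.

\begin{lemma}\label{standard}
Let $\Om$ be $\Om_1$ or $\Om_2$, with its boundary curves numbered $\Gamma_0,\dots,\Gamma_g$ in any order. There is an orientation-preserving bi-Lipschitz homeomorphism $F$ of $\Sp$ with $F(\Om)=G$ and $F(\Gamma_l)=\partial D_l$, which is a smooth diffeomorphism outside a small neighbourhood of $\partial\Om$.
\end{lemma}
\begin{proof}
This is well known, and we recall the argument. Let $\delta$ be the signed distance to $\partial\Om$. Patching together the vertical directions of the Lipschitz graph charts gives a smooth vector field $\xi$ with $\xi\cdot\nabla\delta\ge c>0$ a.e.\ near $\partial\Om$. A fine mollification $\delta'$ of $\delta$ satisfies $\xi\cdot\nabla\delta'\ge c/2$ on a fixed neighbourhood of $\partial\Om$. Thus $\Gamma'=\{\delta'=0\}$ is smooth, and the flow of $\xi$ gives coordinates $\Gamma'\times(-\eta,\eta)$ near $\partial\Om$. In them $\delta$ is Lipschitz and increases at rate at least $c$ in the second variable. So $\partial\Om$ is a Lipschitz graph over $\Gamma'$, of height less than $\eta/2$ if the mollification is fine enough. A map that is piecewise linear on each flow line carries this graph to $\Gamma'$, and $\Om$ to a smooth domain. The complement of that domain consists of $g+1$ disjoint smooth closed discs. By the disc theorem \cite[Chapter 8]{Hirsch}, an orientation-preserving diffeomorphism of $\Sp$ takes them to the $\bar D_l$ in any prescribed order.
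\end{proof}

\begin{lemma}\label{ext}
Every $y\in\mA$ extends to a homeomorphism $Y$ of $\Sp$ with $Y,Y^{-1}\in\mM$ such that, for every gauge $\omega$,
\[
\mu_Y(\Sp)\le C\int_{\Om_1}\omega(Dy)\,dx,\qquad\mu_{Y^{-1}}(\Sp)\le C\int_{\Om_2}\omega(D(y^{-1}))\,dz .
\]
Here $C$ depends only on $\omega$, $\Om_1$ and $\Om_2$.
\end{lemma}
\begin{proof}
Take $F_1,F_2$ from Lemma \ref{standard}, and let $f=F_2\circ y\circ F_1^{-1}:G\to G$. We first extend $f$ to $\bar G$.

Let $x\in\partial G$. Since $f$ has finite Dirichlet integral, there are radii $r\to0$ for which the length of $f(G\cap\partial B(x,r))$ tends to $0$ (the Courant--Lebesgue lemma). As $f$ is proper, this curve lies in a small closed disc $B'$ centred on $\partial G$. The set $G\setminus B'$ is connected, contains $f(\infty)$ and misses the curve. Hence $f(G\cap B(x,r))\subset B'$, and so $f$ has a limit at $x$. The same applies to $f^{-1}$, so $f$ extends to a homeomorphism of $\bar G$. After renumbering the boundary curves of $\Om_2$ we may assume that $f(\partial D_l)=\partial D_l$ for all $l$. This requires only finitely many different maps $F_2$.

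Let $\iota_l$ be the inversion in $\partial D_l$. It contracts distances on every other $\bar D_k$ by a factor of at least $4$. For a reduced word $\gamma=\iota_{l_n}\cdots\iota_{l_1}$ with $n\ge1$, the tile $\gamma(\bar G)$ lies in the disc $\iota_{l_n}\cdots\iota_{l_2}(\bar D_{l_1})$, which is centred on the real axis and has diameter at most $2\cdot4^{1-n}$. These tiles and $\bar G$ cover, locally finitely, the complement of a compact set $E\subset\R$. Two tiles meet only along a common boundary circle.

Define $\tilde f=\gamma f\gamma^{-1}$ on $\gamma(\bar G)$, and $\tilde f=\id$ on $E$. The definitions agree on common circles, because $\iota_l$ fixes $\partial D_l$ pointwise and $f$ preserves it. The map $\tilde f$ preserves every tile and every one of the above discs. It is therefore a homeomorphism of $\Sp$.

The logarithm of the spherical stretch factor of each $\iota_l$ is Lipschitz on $\Sp$. By the chain rule and the diameter bound, that of $\gamma$ oscillates on $\bar G$ by at most $C\sum_n4^{-n}$, uniformly in $\gamma$. Thus \eqref{PAQ} and a change of variables give
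\[
\int_{\gamma(G)}\omega(\Ds\tilde f)\,d\sigma\le C\sigma(\gamma(G))\int_G\omega(\Ds f)\,d\sigma .
\]
We sum this over $\gamma$. The choice $\omega=1+|A|^2$ shows that $\tilde f\in W^{1,2}$, since circles and lines are removable for continuous $W^{1,2}$ functions. Now $Y=F_2^{-1}\circ\tilde f\circ F_1$ satisfies the first estimate. The same construction applied to $y^{-1}$ produces $Y^{-1}$, which gives the second.
\end{proof}

\subsection{Blow-up}
We use the blow-up method of Fonseca \& M\"uller \cite{FM}, but we must control the rescaled maps on the whole sphere.

\begin{lemma}\label{blow}
Let $Y_j\in\mM$ converge uniformly to $Y$, and let $\mu_{Y_j}$ converge weakly$^*$ to a finite measure $\mu$. Let $x_0$ and $z_0=Y(x_0)$ be finite points such that
\begin{itemize}
\item[\rm(i)] $Y^{-1}(z_0)=\{x_0\}$, and $Y$ is differentiable at $x_0$ with $A=DY(x_0)\in M_+$;
\item[\rm(ii)] $r^{-2}|\mu-\alpha\mathcal L^2|(B(x_0,r))\to0$ as $r\to0$, for some $\alpha\ge0$.
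\end{itemize}
Then there is $\Lambda<\infty$ with the following property. For every sequence $r_l\to0+$ there are integers $J_l$ such that, whenever $j_l\ge J_l$, the maps
\begin{equation}\label{ul}
u_l(z)=A^{-1}\,\frac{Y_{j_l}(x_0+r_lz)-z_0}{r_l}
\end{equation}
form a $\Lambda$-flat sequence.
\end{lemma}
Note that (ii) holds for a.e.\ $x_0$, by differentiation of measures.

\begin{proof}
Here constants may depend on $x_0$, $Y$ and $\mu$. By (i), (ii) and compactness,
\begin{equation}\label{comp}
\chi(Y(x),z_0)\approx\chi(x,x_0)\ \text{ on }\Sp,\qquad\mu(\{\chi(\cdot,x_0)<t\})\le Ct^2\ \text{ for all }t>0 .
\end{equation}
Take $J_l$ so large that $\sup\chi(Y_j,Y)\le r_l^2$ for $j\ge J_l$. Write $r=r_l\le1$, $j=j_l$ and $x=x_0+rz$. Differentiability gives $u_l\to\id$ locally uniformly in $\R^2$. By \eqref{comp}, $|u_l(z)|\ge c\min(R,1/r)-Cr$ for $|z|\ge R$. Hence $u_l\to\id$ uniformly on $\Sp$.

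The functions
\[
b_r(x)=\frac{r^2+|x-x_0|^2}{1+|x|^2},\qquad\tilde b_r(w)=\frac{r^2+|w-z_0|^2}{1+|w|^2}
\]
are continuous and positive on $\Sp$. They are comparable to $r^2+\chi(x,x_0)^2$ and $r^2+\chi(w,z_0)^2$ respectively. So $\tilde b_r(Y_j(x))\approx b_r(x)$ by \eqref{comp}. It follows that $\Ds u_l(z)=tA^{-1}\Ds Y_j(x)$ with a scalar $t\approx b_r(x)/\tilde b_r(Y_j(x))\approx1$. Also $d\sigma(z)=r^2b_r(x)^{-2}d\sigma(x)$. Therefore $\mu_{u_l}\le C\nu_{j,r}$, where $\nu_{j,r}$ is the image of $r^2b_r^{-2}\mu_{Y_j}$ under $x\mapsto z$.

As $j\to\infty$, $\nu_{j,r}$ converges weakly$^*$ to the measure $\nu_r$ built in the same way from $\mu$. By (ii), as $r\to0$ the measures $\nu_r$ converge on bounded sets to $\nu=\alpha(1+|x_0|^2)^2\sigma$. Summing \eqref{comp} over dyadic annuli gives
\[
\nu_r(\Sp\setminus B_R)\le Cr^2\int_{\{\chi(x,x_0)\ge c\min(Rr,1)\}}\chi(x,x_0)^{-4}\,d\mu\le C(R^{-2}+r^2).
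\]
Hence $\nu_r\to\nu$ weakly$^*$ on $\Sp$. Weak$^*$ convergence of positive measures on $\Sp$ is metrisable, so after enlarging $J_l$ we have $\nu_{j_l,r_l}\to\nu$. This proves \eqref{flat}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We may assume that $I(y_j)$ converges to its lower limit, and we pass to subsequences without relabelling.

\emph{Step 1: compactness.} By (H2)$^*$, $\eta(t):=\sup_j|\{\det Dy_j<t\}|$ tends to $0$ as $t\to0$. For measurable $E\subset\Om_1$ and $t>0$,
\begin{equation}\label{small}
|E|\le\eta(t)+t^{-1}\int_E\det Dy_j\,dx,
\end{equation}
and the last integral equals $|y_j(E)|$. Let $Y_j$ be the extensions from Lemma \ref{ext}. By (H3)$^*$ we may assume that $\mu_{Y_j}$ converges weakly$^*$ to a finite measure. By (H2)$^*$ and (F3), the spherical Dirichlet integrals of $Y_j$ and $Y_j^{-1}$ are bounded.

By \eqref{small} there is $\varepsilon_0>0$ such that no $Y_j$ maps the complement of a spherical cap of radius at most $\varepsilon_0$ into another such cap. Taking complements, the same holds for $Y_j^{-1}$. Given $x\in\Sp$ and a small $\delta>0$, the Courant--Lebesgue lemma provides a circle about $x$, of chordal radius between $\delta$ and $\sqrt\delta$, whose image under $Y_j$ lies in a cap of radius $C|\log\delta|^{-1/2}$. One of the two sides of this circle is mapped into that cap, and for small $\delta$ it must be the side containing $x$. Thus the $Y_j$ are equicontinuous, and likewise the $Y_j^{-1}$.

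We may therefore assume that $Y_j\to Y$ and $Y_j^{-1}\to Y^{-1}$ uniformly, where $Y$ is a homeomorphism of $\Sp$. It maps $\bar\Om_1$ onto $\bar\Om_2$, and hence $\Om_1$ onto $\Om_2$. Let $y=Y|_{\Om_1}$. Then $y_j\rightharpoonup y$ and $y_j^{-1}\rightharpoonup y^{-1}$ in $W^{1,2}$. If $\det Dy\le0$ on a compact set $E$, then (F2) and \eqref{small} give $|E|=0$. So $y\in\mA$.

\emph{Step 2: the intensities.} Put $d_j=c_2\circ y_j$ and $d=c_2\circ y$. By Lusin's theorem, $c_2$ agrees with a continuous function on $\bar\Om_2$ outside a set $E$ of arbitrarily small measure. The sets $y_j^{-1}(E)$ are uniformly small by \eqref{small}, and $y^{-1}(E)$ is small by (F1). Since $y_j\to y$ uniformly, $d_j\to d$ in measure, and hence in $L^1$.

\emph{Step 3: the polyconvex part.} This step is standard; see \cite{Rindler} for Young measures. We may assume that $(d_j,Dy_j)$ generates a Young measure $\delta_{d(x)}\otimes\nu_x$. Since $\eta(t)\to0$, we have $\nu_x(M_+)=1$ a.e. By (F2), $\int(A,\det A)\,d\nu_x=(Dy(x),\det Dy(x))$ a.e. Lower semicontinuity for Young measures and Jensen's inequality give
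\begin{equation}\label{lsc2}
\liminf_j\int_{\Om_1}\psi_2(c_1,d_j,Dy_j)\,dx\ge\int_{\Om_1}\!\int\psi_2(c_1,d,A)\,d\nu_x(A)\,dx\ge\int_{\Om_1}\psi_2(c_1,d,Dy)\,dx .
\end{equation}

\emph{Step 4: the quasiconvex part.} We show, without using quasiconvexity, that
\begin{equation}\label{lsc1}
\liminf_j\int_{\Om_1}\psi_1(c_1,d_j,Dy_j)\,dx\ge\int_{\Om_1}Q\psi_1(c_1,d,Dy)\,dx .
\end{equation}
We may assume that $f_j=\psi_1(c_1,d_j,Dy_j)$ and $h_j=1+\psi(c_1,d_j,Dy_j)$ converge weakly$^*$ to measures $\kappa$ and $\kappa'$ on $\Om_1$. It suffices to show that the density $k=d\kappa/d\mathcal L^2$ is a.e.\ at least $Q\psi_1(c_1,d,Dy)$.

Almost every $x_0\in\Om_1$ satisfies the hypotheses of Lemma \ref{blow}, is a Lebesgue point of $c_1$ and $d$, and is a point at which $\kappa$ and $\kappa'$ have finite derivatives. In case (H5)(b), (F1) allows us to assume also that $c_1$ is continuous at $x_0$ and $c_2$ at $y(x_0)$. Fix such a point, and put $A=Dy(x_0)$ and $W=\psi_1(c_1(x_0),d(x_0),\cdot)$.

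Choose $r_l\to0$ such that $\kappa+\kappa'$ does not charge the boundary of $B^l=B(x_0,r_l)$. Then choose $j_l\ge\max(l,J_l)$ so large that
\[
\fint_{B^l}f_{j_l}\,dx\to k(x_0),\qquad\sup_l\fint_{B^l}h_{j_l}\,dx<\infty,\qquad\fint_{B^l}|d_{j_l}-d(x_0)|\,dx\to0 .
\]
We claim that
\begin{equation}\label{freeze}
\fint_{B^l}|f_{j_l}-W(Dy_{j_l})|\,dx\to0 .
\end{equation}
In case (a), given $\varepsilon>0$, the integrand is at most $\varepsilon h_{j_l}$ wherever $Dy_{j_l}$ lies outside a certain compact set $E_\varepsilon\subset M_+$. The remaining contribution tends to $0$, because $\psi_1$ is bounded and uniformly continuous on $K\times K\times E_\varepsilon$. In case (b), $c_1-c_1(x_0)$ and $d_{j_l}-d(x_0)$ tend to $0$ uniformly on $B^l$, so the integrand is at most $o(1)h_{j_l}$. This proves \eqref{freeze}.

The maps \eqref{ul} are homeomorphisms, and $ADu_l(z)=Dy_{j_l}(x_0+r_lz)$. By \eqref{freeze} and Corollary \ref{jensen},
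\[
k(x_0)=\lim_l\fint_BW(ADu_l)\,dz\ge QW(A),
\]
which gives \eqref{lsc1}.

Under (H3)$^*$ we have $Q\psi_1=\psi_1$. Adding \eqref{lsc2} and \eqref{lsc1} shows that $I(y)\le\liminf_jI(y_j)$. The assertion about minimisers follows on taking a minimising sequence; if the infimum is infinite, every competitor attains it. \qed

\subsection{The pure displacement problem}
Theorem \ref{cut} does not require injectivity. It therefore applies also to energies, such as those of neo-Hookean growth, that give no control on an inverse.

\begin{theorem}\label{elast}
Let $W:M_+\to[0,\infty)$ be $W^{1,2}$-quasiconvex. Suppose that $1+W$ is a gauge and that $W(A)\to\infty$ as $\det A\to0$. Let $\Om\subset\R^2$ be bounded and open, and let $y_0$ be an orientation-preserving bi-Lipschitz homeomorphism of $\R^2$. Then $\int_\Om W(Dy)\,dx$ attains its minimum on
\[
\{y\in y_0+W^{1,2}_0(\Om,\R^2):\det Dy>0\text{ a.e.}\}.
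\]
\end{theorem}
\begin{proof}
Take $\omega=1+W$. The map $y_0$ has finite energy. Extend a minimising sequence by $y_0$ to maps $Y_j$ of $\Sp$. As $y_0$ is bi-Lipschitz for $\chi$, the masses $\mu_{Y_j}(\Sp)$ are bounded. By the oscillation estimate in (F1), a subsequence converges uniformly on $\Sp$, and weakly in $W^{1,2}_{\rm loc}(\R^2)$, to a map $Y$ with $Y-y_0\in W^{1,2}_0(\Om,\R^2)$. As before, (F2) and \eqref{small} give $\det DY>0$ a.e.

Let $u$ be $Y$ or one of the $Y_j$, and let $B_R\supset\bar\Om$. Then $\int_{B_R}\det Du\,dx=|y_0(B_R)|$, while $u(B_R)\supset y_0(B_R)$ by degree theory. By the area formula in (F1), almost every point has exactly one preimage under $u$. Hence $Y_j\in\mM$. Since preimages of null sets are null, also $Y^{-1}(Y(x_0))=\{x_0\}$ for a.e.\ $x_0$.

Lemma \ref{blow} thus applies, along a subsequence, at a.e.\ $x_0\in\Om$. Repeat Step 4 above with $f_j=W(DY_j)$, for which \eqref{freeze} is trivial, and use the second case of Corollary \ref{jensen}. This gives $\int_\Om W(DY)\,dx\le\liminf_j\int_\Om W(DY_j)\,dx$.
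\end{proof}

\section{Relaxation and necessity of quasiconvexity}\label{relax}
\subsection{The relaxed functional}
We now impose no convexity condition on $\psi$, and put
\[
\bar I(y)=\int_{\Om_1}Q\psi(c_1(x),c_2(y(x)),Dy(x))\,dx .
\]
In contrast with \cite{CD}, the envelope is not assumed to be polyconvex.

\begin{theorem}\label{rel}
Assume {\rm(H1), (H2)$^*$, (H4)}, and {\rm(H5)} with $\psi_1=\psi$. Suppose that $C^{-1}\omega\le1+\psi\le C\omega$ for a polyconvex gauge $\omega$. Then for every $y\in\mA$,
\[
\bar I(y)=\min\Big\{\liminf_jI(y_j):y_j\in\mA,\ y_j\to y\text{ uniformly}\Big\}.
\]
Moreover $\bar I$ attains its minimum on $\mA$, and $\min_\mA\bar I=\inf_\mA I$.
\end{theorem}
\begin{proof}
The lower bound is \eqref{lsc1}. For the upper bound we may assume that $\bar I(y)<\infty$. Since $Q\omega=\omega$, we have $1+Q\psi\ge C^{-1}\omega$. So $\omega(Dy)\in L^1$ and $I(y)<\infty$.

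Let $Y$ be the extension of $y$, let $e(x)$ be the integrand of $\bar I(y)$, and fix $\varepsilon>0$. Almost every $x_0$ has the following properties: Lemma \ref{blow} applies to the constant sequence $Y$, the point $x_0$ is a Lebesgue point of $c_1$ and $e$, and $z_0=y(x_0)$ is a Lebesgue point of $c_2$. At such a point put $A=Dy(x_0)$, and choose $\varphi\in\mT$ with
\[
\fint_B\psi(c_1(x_0),c_2(z_0),AD\varphi)\,dx<e(x_0)+\varepsilon .
\]

We use the cut-off inside out. Let $u_l$ be given by \eqref{ul} with $r_l=1/l$. The map $\iota(z)=1/z$ is an orientation-preserving isometry of $\Sp$, so the sequence $\iota u_l\iota$ is $C\Lambda$-flat. Apply Theorem \ref{cut} to it, extend the resulting maps $v_l$ by the identity, and put $w_l=\iota v_l\iota$. Then $w_l$ is a homeomorphism of $\Sp$ that equals $u_l$ outside $B_{1/s_N}$ and the identity on $B_{1/R_N}$. The integral of $\omega(Dw_l)$ over the annulus in between has upper limit at most $C\Lambda/N$. Redefine $w_l(z)=\varphi(R_Nz)/R_N$ on $B_{1/R_N}$, and set
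\[
\tilde y_l(x)=z_0+r_lAw_l((x-x_0)/r_l).
\]
This map agrees with $y$ outside $B^l=B(x_0,r_l/s_N)$, and maps $B^l$ onto $y(B^l)$.

On $B_{1/R_N}$ we have $c_1(x_0+r_lz)\to c_1(x_0)$ and $c_2(z_0+r_lAw_l(z))\to c_2(z_0)$ in measure. The second statement holds because $w_l$ is there a fixed map under which preimages of null sets are null. By dominated convergence,
\[
\limsup_l\fint_{B^l}\psi(c_1,c_2\circ\tilde y_l,D\tilde y_l)\,dx\le e(x_0)+\varepsilon+C(x_0)/N .
\]
Choose $N$ with $C(x_0)/N<\varepsilon$. For all large $l$, the energy of $\tilde y_l$ on $B^l$ is then at most $\int_{B^l}(e+2\varepsilon)\,dx$, and $\operatorname{diam}y(B^l)<\varepsilon$.

By Vitali's theorem we can select finitely many such discs, with disjoint closures in $\Om_1$, outside which $y$ has energy less than $\varepsilon$. Modifying $y$ in each of them gives an orientation-preserving $W^{1,2}$ homeomorphism $y_\varepsilon$ onto $\Om_2$ with
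\[
|y_\varepsilon-y|\le\varepsilon,\qquad I(y_\varepsilon)\le\bar I(y)+(2|\Om_1|+1)\varepsilon .
\]
By (H2)$^*$ and (F3), $y_\varepsilon\in\mA$. This proves the formula for $\bar I$, and with it $\inf\bar I=\inf I$. The infimum is finite by Lemma \ref{standard}. By Step 1 of the proof of Theorem \ref{main}, a minimising sequence for $I$ has a limit point in $\mA$, and this minimises $\bar I$.
\end{proof}

\begin{corollary}
Let $\psi$ be as in Theorem \ref{rel}. Then $I$ is lower semicontinuous on $\mA$ under uniform convergence, for all intensities allowed by {\rm(H4)} and {\rm(H5)}, if and only if every $\psi(c,d,\cdot)$ is $\omega$-quasiconvex.
\end{corollary}
\begin{proof}
Sufficiency is contained in Theorem \ref{main}. Conversely, take constant intensities $c,d$, and let $A\in M_+$. The map $F_2^{-1}\circ F_1$ given by Lemma \ref{standard} is bi-Lipschitz, and is a diffeomorphism on some disc in $\Om_1$. Composing it with a diffeomorphism supported in that disc, we obtain a bi-Lipschitz $y\in\mA$ with $Dy=A$ on a smaller disc. Lower semicontinuity and Theorem \ref{rel} give $I(y)=\bar I(y)<\infty$. Since $Q\psi\le\psi$, this forces $Q\psi(c,d,A)=\psi(c,d,A)$.
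\end{proof}

\subsection{An invariant example that is not polyconvex}
For integrands \eqref{basic}, the invariance requirements of \cite{BH} ask that $\Psi$ be isotropic, vanish exactly on $SO(2)$, and satisfy $\Psi(A)=\det A\,\Psi(A^{-1})$. We check that Theorem \ref{main} goes beyond polyconvexity even within this class.

Alibert \& Dacorogna \cite{AD} proved that $H(A)=|A|^2(|A|^2-2\gamma\det A)$ is quasiconvex in Morrey's sense for some $\gamma>1$. Writing $\delta=\det A$, let $\omega(A)=(1+\delta^{-3})|A|^4$ and
\[
\Psi(A)=\big(t^{-4}(1+\delta^{-3})H(A)+|\delta-1|\big)^++\varepsilon\big(\omega(A)-4(1+\delta)\big),\qquad t,\varepsilon>0 .
\]
The gauge $\omega$ is polyconvex. Also $\omega\ge4(\delta^2+\delta^{-1})\ge4(1+\delta)$, with equality throughout exactly on $SO(2)$. Since $H(\one)<0$ and $\delta H(A^{-1})=\delta^{-3}H(A)$, the function $\Psi$ has the three properties above. Moreover $1+\Psi$ is comparable to $\omega$, so (H2)$^*$ holds.

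If $\varphi\in\mT$, then $A\varphi$ and its inverse are in $W^{1,4}$, by (F3) and a change of variables. As $H$ has quartic growth, its quasiconvexity inequality applies to both maps. Hence $H$ and $\delta^{-3}H$ satisfy the quasiconvexity inequality on $\mT$. By Jensen's inequality, $\Psi$ is $\omega$-quasiconvex.

Since $H(s\one)=s^4H(\one)$, the function $H$ has no minorant on $M_+$ that is affine in $(A,\det A)$. There are therefore finitely many $A_i\in M_+$ and convex weights $\lambda_i$ with
\[
\sum\lambda_i(A_i,\det A_i)=(\one,1),\qquad\sum\lambda_iH(A_i)<H(\one).
\]
For fixed $A$ and $t\to\infty$, the first term of $\Psi(tA)$ equals $H(A)+t^2\det A-1+O(t^{-6})$. If we take $t$ large and then $\varepsilon$ small, we get $\sum\lambda_i\Psi(tA_i)<\Psi(t\one)$. Thus $\Psi(A)+(1+\det A)|c-d|^2$ satisfies the hypotheses of Theorem \ref{main}, and is not polyconvex for any $c,d$.

\section{Remarks on the scope of the method}\label{remarks}
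Our results are confined to the plane. The branch values of $\beta$ form a finite set, which a small perturbation makes $u_j$ fix. For $n\ge3$ they would form a set of codimension two, and we do not know how to straighten its image at a controlled cost. The proof also needs an extension to the sphere with bounded energy. This is available when the target domain or the boundary values are prescribed, but we have not treated traction-free boundaries.

Quasiconvexity is tested here on Sobolev maps of finite energy, and Section \ref{relax} shows that this is the condition that characterises lower semicontinuity. Whether Lipschitz test maps give the same condition is a question about the Lavrentiev phenomenon for affine boundary data, which we leave open.

Finally, (H5) is used only in \eqref{freeze}, to handle energy concentrating on the small set where the intensities are far from their limits. It is automatic for the integrands \eqref{basic} and in the polyconvex case. We do not know whether it can be dropped in general.

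\end{document}
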